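# An entropic Busemann theorem: proof of the Ball–Nayar–Tkocz reverse entropy power conjecture

Claude

*Autonomous unpublished manuscript*

**Abstract.** We prove that $e^{h(X+Y)}\le e^{h(X)}+e^{h(Y)}$ for every symmetric log-concave pair $(X,Y)$ of real random variables, with no independence assumption. This was conjectured by Ball, Nayar and Tkocz. More generally, for a symmetric log-concave vector $Z$ in $\mathbb R^n$ and every Rényi order $0<\alpha<\infty$, the function $v\mapsto e^{h_\alpha(v\cdot Z)}$ is a norm, with a dimension-free deficit in the triangle inequality. In particular, all $p$-cross-section bodies of a symmetric convex body are convex. We extend the norm property to heavy-tailed convex measures in explicit ranges, and show that its conjectured extension to all convex measures is false.

## 1. Introduction

For a real random variable $X$ with density $p$, the Rényi entropies are
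$$h_\alpha(X)=\frac1{1-\alpha}\log\int p^\alpha,\qquad h(X)=h_1(X)=-\int p\log p,\qquad h_\infty(X)=-\log\|p\|_\infty .$$
For a random vector $Z$ in $\mathbb R^n$ with density $f$, put
$$N_\alpha(v)=e^{h_\alpha(v\cdot Z)},\qquad N_\alpha(0)=0 .$$
We call $Z$ *symmetric* if $f$ is even. For $\kappa\in[-\infty,0)$ we call $Z$ *$\kappa$-concave* if $f^{-1/\beta}$ is convex, where $\beta=n-1/\kappa$. The case $\kappa=0$ means that $f$ is log-concave. These classes grow as $\kappa$ decreases, and $\kappa=-\infty$ gives the *convex measures*.

### Background

Bobkov and Madiman [BM] reversed the entropy power inequality for independent vectors with sufficiently convex laws, up to a constant factor and a choice of linear position. Ball, Nayar and Tkocz [BNT, Conjecture 1] proposed an exact reversal for one-dimensional marginals, which allows dependence: *if $Z$ is symmetric and log-concave, then $N_1$ is a norm.* Equivalently,
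$$e^{h(X+Y)}\le e^{h(X)}+e^{h(Y)}\tag{1}$$
for every symmetric log-concave $(X,Y)$ in $\mathbb R^2$. Madiman, Melbourne and Xu [MMX] extended the conjecture to all orders $\alpha$ and all symmetric convex measures; see also [Li, §3.1].

To our knowledge, the best previous results are the following.

* **Order $\infty$.** This is Busemann's theorem [Bus]. It was extended to log-concave measures in [Ba] and to convex measures in [Bob, MMX]. Order $0$ is elementary.
* **Order $2$.** The log-concave case is due to Gardner and Giannopoulos [GG] for convex bodies and to Li [Li] in general.
* **Shannon entropy.** In [BNT], (1) is proved with an extra factor $e$, and also with $h/5$ in place of $h$. Combining order $2$ with the entropy comparison in [FMW] lowers the factor to $e/2$. The exact inequality was known when $Y$ has the law of a positive multiple of $X$ [CZ, BNT].
* **Special distributions.** For uniform measures on planar convex bodies, the question amounts to the convexity of radial mean bodies, which is now known for all orders; see [La]. Han, Zhan, Zhou and Zhu [HZZZ] recently proved the sharp bound for weighted differences of i.i.d. log-concave vectors when $\alpha\ge1$.

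The second conjecture of [BNT], on concavity of entropy, is a different statement. It was recently disproved in [Luo].

### Results

**Theorem 1.** *Let $Z$ be a symmetric log-concave random vector in $\mathbb R^n$ and let $0<\alpha<\infty$. Then $N_\alpha$ is a norm. Moreover, there is $c_\alpha>0$, depending only on $\alpha$, such that*
$$v\longmapsto N_\alpha(v)-c_\alpha\sqrt{\operatorname{Var}(v\cdot Z)}$$
*is convex.*

This proves the conjecture of [BNT] and the whole log-concave case of the conjecture of [MMX]. Writing $\sigma$ for standard deviation, it strengthens (1) to
$$e^{h(X)}+e^{h(Y)}-e^{h(X+Y)}\ \ge\ c_1(\sigma_X+\sigma_Y-\sigma_{X+Y}).$$
The constant $1$ in (1) is optimal, as one sees by letting $Y\to X$.

For a convex body $K$ and $p>-1$, the *$p$-cross-section body* $C_pK$ of [GG] has radial function
$$u\longmapsto\Big(\frac1{|K|}\int_K|K\cap(x+u^\perp)|^p\,dx\Big)^{1/p},$$
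with the geometric mean at $p=0$. This equals $|K|/N_{p+1}(u)$ when $Z$ is uniform on $K$. We obtain the following extension of Busemann's theorem, which is the case $p=\infty$.

**Corollary.** *If $K$ is a symmetric convex body, then $C_pK$ is strictly convex for every $-1<p<\infty$.*

Without symmetry, $C_pK$ need not be convex for $p>1$ [GG].

Our second theorem concerns heavy tails.

**Theorem 2.** *Let $Z$ be a symmetric $\kappa$-concave random vector in $\mathbb R^n$.*

*(a) If $\kappa\ge-1$, then $N_\alpha$ is a norm for every $\alpha\ge2$.*

*(b) If $\kappa\ge-1/22$, then $N_\alpha$ is a norm for every $\alpha\ge1$.*

*(c) For every $\kappa<-1$ there is a planar example for which $N_2$ is not a norm. For all sufficiently negative $\kappa$ there is one for which $N_1$ is not a norm.*

Thus the threshold in (a) is sharp, and the conjecture of [MMX] fails in full generality. The constant in (b) is not optimized.

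### Method

We compute the second derivative of $\theta\mapsto e^{h_\alpha(X+\theta Y)}$ in terms of the conditional mean and variance of $Y$ given $X$ (§2). A weighted Hardy inequality reduces its positivity to a pointwise estimate on each line $X=t$ (§3). Busemann's theorem in one more dimension gives this estimate where the density of $X$ is large. A transport argument gives it where the density is small (§4). The two ranges overlap (§5).

We use three known facts.

**(F1)** Surjective linear images of $\kappa$-concave vectors are $\kappa$-concave [Bor].

**(F2)** If $Z$ is symmetric and $(-\infty)$-concave, then $N_\infty$ is a norm [Bus, Ba, Bob, MMX]. Here $1/N_\infty(v)$ is the density of $v\cdot Z$ at $0$.

**(F3)** The following moment bounds are standard; see [BGVV].

* A density $q$ on $\mathbb R$ with variance $\sigma^2$ satisfies $12\sigma^2\|q\|_\infty^2\ge1$.
* A nonnegative log-concave variable $\Delta$ satisfies $\mathbb E\Delta^2\le2(\mathbb E\Delta)^2$.
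* An even log-concave density $f$ on $\mathbb R^2$ with covariance matrix $\Sigma$ satisfies $f(0)^2\det\Sigma\le L$, for an absolute constant $L$.

## 2. Reduction and second variation

### Reduction to regular planar densities

The function $N_\alpha$ is even, $1$-homogeneous and positive away from $0$. Its convexity can be checked on lines $u+\theta v$ with $u,v$ linearly independent. By (F1), it therefore suffices to consider a symmetric $\kappa$-concave pair $(X,Y)$ with density $f$. Put
$$N(\theta)=e^{h_\alpha(X+\theta Y)},\qquad \sigma(\theta)=\sqrt{\operatorname{Var}(X+\theta Y)}.$$
For Theorem 1 we must show that $N-c_\alpha\sigma$ is convex. For Theorem 2(a,b) we must show that $N$ is convex, and by (F2) we may assume $\alpha<\infty$.

Call an even density $f=e^{-W}$ *regular* if $W$ is a positive definite quadratic form plus a smooth function whose derivatives of every order $\ge1$ are bounded. We claim that it suffices to treat regular densities.

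Let $\Psi=-\log f$ if $\kappa=0$. If $-1\le\kappa<0$, let $\Psi=f^{-1/\beta}$, where $\beta=2-1/\kappa\ge3$. We take $\Psi$ lower semicontinuous. Convexity and integrability give $\Psi(z)\ge a|z|-a'$ in the first case and $\Psi(z)\ge a(1+|z|)$ in the second, for some $a>0$.

Let $\Psi_j$ be the infimal convolution of $\Psi$ with $j|\cdot|$, smoothed by an even mollifier of radius $j^{-2}$. Then $\Psi_j$ is even and convex, its derivatives of order $\ge1$ are bounded, and $\Psi_j\to\Psi$ pointwise. For $j\ge a$ it obeys the same lower bound as $\Psi$. In the two cases, set
$$f_j\propto \exp\big(-\Psi_j-|z|^2/j\big),\qquad\text{respectively}\qquad f_j\propto\big(\Psi_j+e^{|z|^2}/j\big)^{-\beta}.$$
These densities are regular and $\kappa$-concave, and they converge pointwise to $f$. They are dominated by a multiple of $e^{-a|z|}$, respectively $(1+|z|)^{-\beta}$. By dominated convergence, the marginal densities and the values $N(\theta)$ converge for all the orders $\alpha$ under consideration. When $\kappa=0$, so does $\sigma(\theta)$. Convexity passes to the limit, which proves the claim.

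Regularity and $\kappa$-concavity are invariant under invertible linear maps. Hence **it suffices to prove, for regular $f$, that $N''(0)\ge c_\alpha\sigma''(0)$ in Theorem 1 and that $N''(0)\ge0$ in Theorem 2(a,b).** We assume regularity through §6.

### Notation

Let $p_\theta$ be the density of $X+\theta Y$, and let $p=p_0$. Define
$$m(x)=\mathbb E[Y\mid X=x],\qquad s(x)=\operatorname{Var}(Y\mid X=x),$$
$$V=\log\frac{p(0)}{p},\qquad w=e^{-\alpha V},\qquad A=V',\qquad C=-\frac{(ps)'}p .$$
The functions $p,s,V$ are even, and $m,A,C$ are odd. By (F1), $V$ is nondecreasing on $[0,\infty)$.

Given $X+\theta Y=x$, the density of $Y$ is a Gaussian density with mean linear in $x$, multiplied by the exponential of a uniformly Lipschitz function. Its moments therefore grow at most polynomially in $x$. It follows that, locally uniformly in $\theta$, every derivative of $p_\theta(x)$ is bounded by a polynomial times $p_\theta(x)$. Also $-\log p_\theta(x)=a_\theta x^2+O(1+|x|)$ with $a_\theta>0$, and $m,s,V$ and their derivatives have polynomial growth. These bounds justify the differentiations and integrations by parts in $x$ below.

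**Lemma 3.** *For $0<\alpha<\infty$,*
$$\frac{N''(0)}{N(0)}=\frac{\alpha}{\int_0^\infty w}\left[\int_0^\infty wAC-\min_{c\in\mathbb R}\int_0^\infty w\,(m'-c)^2\right].\tag{2}$$

*Proof.* Since $p_\theta(x)=\int f(x-\theta y,y)\,dy$, at $\theta=0$ we have
$$\partial_\theta p_\theta=-(pm)',\qquad \partial_\theta^2p_\theta=\big(p(s+m^2)\big)''.\tag{3}$$
We also have the algebraic identity
$$p'\big(p(s+m^2)\big)'-\big((pm)'\big)^2=p^2(AC-m'^2).$$
For $\alpha\neq1$ put $I(\theta)=\int p_\theta^\alpha$. Differentiating and integrating by parts gives
$$I'(0)=(1-\alpha)\int p^\alpha m',\qquad I''(0)=\alpha(1-\alpha)\int p^\alpha(AC-m'^2).$$
Since $N=I^{1/(1-\alpha)}$, it follows that
$$N''(0)/N(0)=\alpha\big[\mathbb E_\alpha(AC)-\operatorname{Var}_\alpha(m')\big],$$
where the expectation and variance refer to the density proportional to $p^\alpha$.

For $\alpha=1$, the same computation gives $(\log N)'(0)=\int pm'$ and $(\log N)''(0)=\int p(AC-m'^2)$. This yields the same formula. Finally, $AC$ and $m'$ are even, so we may restrict to the half-line. ∎

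## 3. A pointwise criterion

For $t>0$ and $b\in\mathbb R$, put
$$\mu(t)=\frac{m(t)}t,\qquad B(t)=m'(t)-\mu(t)=t\mu'(t),$$
$$R(t,b)=C(t)+2bB(t)+b^2A(t).$$
For a function $\varphi=\varphi(u)$ on $[0,\infty)$, write
$$\langle\varphi\rangle(t)=\frac1t\int_0^t\varphi\big(V(t)-V(x)\big)\,dx .$$
This is an average of the values of $\varphi$ on $[0,V(t)]$. If $\varphi$ is continuous and piecewise $C^1$, then almost everywhere
$$\big(t\langle\varphi\rangle\big)'=\varphi(0)+tA\langle\varphi'\rangle.\tag{4}$$

For Theorem 1, only the case $\nu(u)=u$, $\chi=1$ of the next proposition is needed.

**Proposition 4.** *Let $\nu$ be convex, $C^1$ and piecewise $C^2$ on $[0,\infty)$, with $\nu(0)=0$ and $\nu'(0)=1$. Assume that $\nu'(u)=O(e^{\lambda u})$ for some $\lambda<\alpha$, and that $\chi:=\nu'-\nu''/\alpha>0$. Put $\gamma=\langle\nu\rangle/\langle\chi\rangle$. Suppose that, for some continuous $\eta\ge0$,*
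$$tR(t,b)\ge\gamma(t)\,b^2+\eta(t)\qquad\text{for all }t>0,\ b\in\mathbb R.\tag{5}$$
*Then*
$$\frac{N''(0)}{N(0)}\ \ge\ \frac{\alpha}{\int_0^\infty w}\int_0^\infty\frac{wA\eta}{t}\,dt\ \ge\ 0 .$$

*Proof.* Unmarked integrals are over $(0,\infty)$. Put $D=tC-\eta$. By (5), the quadratic $D+2tBb+(tA-\gamma)b^2$ is nonnegative for all $b$. Hence
$$D\ge0,\qquad tA-\gamma\ge0,\qquad t^2B^2\le(tA-\gamma)D.\tag{6}$$

Let $\rho=tAw\ge0$. We have $(m'-c)^2=B^2+\big(t(\mu-c)^2\big)'$ and $w'=-\alpha Aw$. Integration by parts gives
$$\int w(m'-c)^2=\int wB^2+\alpha\int(\mu-c)^2\rho.\tag{7}$$

We bound the last term by the test-function method for spectral gaps, as in [CW]. Set
$$\Phi=wt\langle\nu\rangle,\qquad g=\alpha\langle\nu\rangle-\langle\nu'\rangle .$$
By (4), $\Phi'=-g\rho$. Since $\Phi$ vanishes at $0$ and at $\infty$,
$$\int_t^\infty g\rho=\Phi(t)=-\int_0^tg\rho.\tag{8}$$
Using (4) again, together with $\nu'\ge1$, we get
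$$tg'=\alpha tA\langle\chi\rangle-\alpha\langle\nu\rangle+\langle\nu'\rangle-1\ \ge\ \alpha\langle\chi\rangle(tA-\gamma)\ \ge\ 0 .$$
Since $\mu'=B/t$, (6) now gives $\mu'^2\le g'J$, where $J=D/(\alpha t^3\langle\chi\rangle)\ge0$. By Cauchy–Schwarz, for $0<x<y$,
$$(\mu(y)-\mu(x))^2\le\big(g(y)-g(x)\big)\int_x^yJ .$$
Let $M=\int\rho$. Tonelli's theorem and (8) give
$$\begin{aligned}
\min_c\int(\mu-c)^2\rho&=\frac1M\iint_{x<y}(\mu(y)-\mu(x))^2\rho(x)\rho(y)\,dx\,dy\\
&\le\frac1M\int J(t)\iint_{x<t<y}\big(g(y)-g(x)\big)\rho(x)\rho(y)\,dx\,dy\,dt\\
&=\int J\Phi=\frac1\alpha\int\frac{w\gamma D}{t^2}.
\end{aligned}$$
Insert this and (6) into (7):
$$\min_c\int w(m'-c)^2\le\int\frac{w(tA-\gamma)D}{t^2}+\int\frac{w\gamma D}{t^2}=\int wAC-\int\frac{wA\eta}t .$$
The proposition follows from (2). ∎

## 4. Two lower bounds for $R$

Fix $t>0$. Replacing $Y$ by $Y-\mu(t)X$ preserves symmetry, regularity and $\kappa$-concavity. It does not change $p$, $s$, $B$ or $R$. So **in this section we assume $m(t)=0$.** Then $B(t)=m'(t)$. Since $\int(y-b)^2f(x,y)\,dy=p\,\big(s+(m-b)^2\big)$, we obtain
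$$R(t,b)=-\frac1{p(t)}\,\partial_x\Big|_{x=t}\int(y-b)^2f(x,y)\,dy=\mathbb E\big[(Y-b)^2W_x(t,Y)\,\big|\,X=t\big].\tag{9}$$

The first bound comes from adjoining a uniform coordinate, an idea we take from Bobkov's treatment of floating bodies [Bob].

**Lemma 5.** *If $\kappa\ge-1$, then for all $b$,*
$$tR(t,b)\ge2\Big(1-\frac1{\langle e^u\rangle(t)}\Big)b^2.\tag{10}$$
*In particular $C\ge0$ on $(0,\infty)$, and therefore $s(0)\ge e^{-V(t)}s(t)$.*

*Proof.* Let $U$ be uniform on $[-1,1]$ and independent of $(X,Y)$. Since $f^{-1/3}$ is convex, $(X,Y,U)$ is a symmetric $(-\infty)$-concave vector in $\mathbb R^3$.

For $\tau>0$, the density of $X+\theta Y+\tau U$ at $0$ is $\tau^{-1}\int_0^\tau p_\theta$. By (F2), the function
$$\theta\longmapsto\frac{t+b\theta}{G(\theta)},\qquad\text{where } G(\theta)=\int_0^{t+b\theta}p_\theta,$$
is convex near $0$.

Use (3), the equalities $m(0)=m(t)=0$, and the evenness of $p(s+m^2)$. With all functions of $x$ evaluated at $t$, they give
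$$G'(0)=bp,\qquad G''(0)=(ps)'-2bpm'+b^2p'=-pR(t,b).$$
Writing $G=G(0)$, convexity therefore gives
$$0\le\frac{p}{G^2}\Big[tR(t,b)-2b^2+\frac{2tp}{G}\,b^2\Big].$$
Since $G/(tp)=\langle e^u\rangle(t)$, this is (10). Taking $b=0$ gives $C(t)\ge0$. As $t$ was arbitrary, $ps$ is nonincreasing on $[0,\infty)$. ∎

For the second bound, let $\xi$ have the conditional law of $Y$ given $X=t$. Let $T$ be the increasing map for which $T(\xi)$ has the conditional law of $Y$ given $X=0$. Both $\xi$ and $T(\xi)$ have mean zero. Since $T$ is increasing, $\mathbb E[\xi T(\xi)]\ge0$.

Define $\Lambda(u)=u$ if $\kappa=0$, and
$$\Lambda(u)=r(1-e^{-u/r}),\qquad r=\beta-1=1-1/\kappa,\qquad\text{if }\kappa<0 .$$

**Lemma 6.** *With $V=V(t)$ and $s=s(t)$, for all $b$,*
$$tR(t,b)\ge\Lambda(V)\,b^2+\big(\Lambda(V)-2\big)s+2\,\mathbb E[\xi T(\xi)].\tag{11}$$

*Proof.* We use the "above the tangent" argument of mass transport (compare [CE]), with a quadratic weight. The map $T$ is smooth, and the change of variables formula reads
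$$f(t,y)=e^{-V}f(0,T(y))\,T'(y).$$
Below, derivatives of $W$ are evaluated at $(t,y)$. If $\kappa=0$, convexity of $W$ gives
$$tW_x-(T-y)W_y\ \ge\ W(t,y)-W(0,T)=V-\log T'\ \ge\ V+1-T'.$$
If $\kappa<0$, convexity of $e^{W/\beta}$ and the weighted AM–GM inequality give
$$tW_x-(T-y)W_y\ \ge\ \beta-\beta\,(e^{-V}T')^{1/\beta}\ \ge\ \beta-re^{-V/r}-T'.$$
In both cases,
$$tW_x\ge\Lambda(V)+1-T'+(T-y)W_y.\tag{12}$$

Both conditional densities have two-sided Gaussian bounds, so $T$ grows at most linearly. The density of $\xi$ is proportional to $e^{-W(t,\cdot)}$, so integration by parts gives
$$\mathbb E\big[(\xi-b)^2(T-\xi)W_y\big]=\mathbb E\big[2(\xi-b)(T-\xi)+(\xi-b)^2(T'-1)\big].$$
The term containing $T'$ is integrable by monotone convergence, because $T'\geq0$.

Multiply (12) by $(y-b)^2$, take expectations and use (9). The terms containing $T'$ cancel, leaving
$$tR(t,b)\ge\Lambda(V)(s+b^2)+2\,\mathbb E\big[(\xi-b)(T(\xi)-\xi)\big].$$
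Since $\mathbb E\xi=\mathbb ET(\xi)=0$, this is (11). ∎

In the log-concave case, the last term of (11) has a useful lower bound.

**Lemma 7.** *If $\kappa=0$, then*
$$2\,\mathbb E[\xi T(\xi)]\ \ge\ \sqrt{s(t)s(0)}\ \ge\ e^{-V(t)/2}s(t).$$

*Proof.* Let $\zeta$ be any centered log-concave variable with distribution function $F$, and let $\zeta'$ be an independent copy. Then $|\zeta-\zeta'|$ is log-concave, with second moment $2\operatorname{Var}\zeta$. By (F3),
$$4\operatorname{Cov}(\zeta,F(\zeta))=\mathbb E|\zeta-\zeta'|\ge\sqrt{\operatorname{Var}\zeta}.$$
Since $\operatorname{Var}F(\zeta)=1/12$, the correlation of $\zeta$ with $F(\zeta)$ is at least $\sqrt3/2$. In other words, the angle in $L^2$ between $\zeta$ and $F(\zeta)-\frac12$ is at most $\pi/6$.

Apply this to $\zeta=\xi$ and to $\zeta=T(\xi)$. The uniform variable $F(\zeta)$ is the same in both cases, because $T$ is increasing. Hence the angle between $\xi$ and $T(\xi)$ is at most $\pi/3$, which is the first inequality. The second follows from Lemma 5. ∎

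## 5. Proof of Theorem 1

Let $\kappa=0$ and take $\nu(u)=u$ in Proposition 4. Then $\chi=1$ and
$$\gamma(t)=V(t)-\frac1t\int_0^tV\ \in\ [0,V(t)].$$
We claim that
$$tR(t,b)\ge\gamma(t)\,b^2+\big(V(t)-2\big)_+\,s(t)\qquad\text{for all }t>0,\ b\in\mathbb R.\tag{13}$$
The only numerical input is $0.45<e^{-0.775}<0.47$.

**Case $V(t)\le1.55$.** By Jensen's inequality, $\langle e^u\rangle\ge e^\gamma$. So Lemma 5 gives $tR\ge2(1-e^{-\gamma})b^2$. The concave function $2(1-e^{-u})-u$ vanishes at $0$ and is positive at $1.55$. Hence $2(1-e^{-\gamma})\ge\gamma$, and (13) follows.

**Case $V(t)>1.55$.** Lemmas 6 and 7 give
$$tR\ge Vb^2+\big(V-2+e^{-V/2}\big)s .$$
The function $u-2+e^{-u/2}$ is increasing on $[0,\infty)$ and positive at $1.55$. So the coefficient of $s$ is at least $(V-2)_+$. Since $V\ge\gamma$, (13) follows.

Proposition 4 now yields, for every $\alpha>0$,
$$N''(0)\ \ge\ \frac{\alpha N(0)}{\int_0^\infty w}\int_0^\infty e^{-\alpha V}\,V'\,(V-2)_+\,\frac{s}{t}\,dt\ \ge\ 0.\tag{14}$$
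This already proves that $N_\alpha$ is a norm.

For the quantitative statement, we estimate the factors in (14).

* The conditional density of $Y$ given $X=t$ is at most $f(0)/p(t)$. By (F3), $s(t)\ge p(t)^2/(12f(0)^2)$. Also $2tp(t)\le1$. Hence
$$\frac{s(t)}t\ge\frac{p(0)^3e^{-3V(t)}}{6f(0)^2}.$$
* Since $h_\alpha\ge h_\infty$, we have $N(0)\ge1/p(0)$.
* We have $\int_0^\infty w\le\max(1,1/\alpha)/(2p(0))$. This is clear for $\alpha\ge1$. For $\alpha<1$ it follows from $\alpha V(x)\ge V(\alpha x)$.

Substituting $u=V(t)$ in (14) gives
$$N''(0)\ge c_\alpha'\,\frac{p(0)^3}{f(0)^2},\qquad c_\alpha'=\frac{\alpha\min(1,\alpha)}3\int_2^\infty(u-2)e^{-(\alpha+3)u}\,du>0 .$$
Let $\Sigma$ be the covariance matrix of $(X,Y)$. Direct differentiation gives $\sigma''(0)=\det\Sigma/\sigma(0)^3$. By (F3),
$$\frac{p(0)^3}{f(0)^2}\ge\frac{\det\Sigma}{12^{3/2}L\,\sigma(0)^3}.$$
Thus $N''(0)\ge c_\alpha\sigma''(0)$ with $c_\alpha=c'_\alpha/(12^{3/2}L)$. By the reduction in §2, Theorem 1 follows. ∎

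## 6. Proof of Theorem 2(a,b)

### Part (a)

Take $\nu(u)=e^u-1$ and $\eta=0$ in Proposition 4. Then $\chi=(1-1/\alpha)e^u$. For $\alpha\ge2$,
$$\gamma=\frac\alpha{\alpha-1}\Big(1-\frac1{\langle e^u\rangle}\Big)\le2\Big(1-\frac1{\langle e^u\rangle}\Big).$$
So (5) follows from Lemma 5. ∎

### Part (b)

We may assume $\kappa=-1/22$, so that $\Lambda(u)=23(1-e^{-u/23})$. Let $u_0=2.1$. Then $\Lambda(u_0)\ge u_0-u_0^2/46>2$.

Define the $C^1$ function $\nu$ by
$$\nu(u)=u+\frac{u^2}4-\frac{u^5}{375}\quad\text{on }[0,u_0],\qquad \nu''=\frac{\nu'}8\quad\text{on }(u_0,\infty).$$
On $[0,u_0]$ we have $\nu''=\frac12-\frac{4}{75}u^3>0$, so $\nu$ is convex. Put $\chi_1=\nu'-\nu''$. Explicitly,
$$\chi_1=\frac{1+u}2+\frac{4u^3-u^4}{75}\quad\text{on }[0,u_0],\qquad \chi_1=\frac78\nu'\quad\text{on }(u_0,\infty).$$
For $\alpha\ge1$ we have $\chi\ge\chi_1>0$, and hence $\gamma\le\langle\nu\rangle/\langle\chi_1\rangle$. We need three properties of these functions.

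**(i) $e^{-u}\chi_1$ is nonincreasing on $[0,u_0]$.** Indeed,
$$\chi_1-\chi_1'=u\Big(\frac12-\frac{4u}{25}\Big)+\frac{u^3(8-u)}{75}\ge0 .$$

**(ii) $\nu\le2(1-e^{-u})\chi_1$ on $[0,u_0]$.** The bound $x\coth x\le1+x^2/3$ gives $u/(1-e^{-u})\le1+u/2+u^2/12$. Expanding,
$$2\chi_1-\frac\nu u\Big(1+\frac u2+\frac{u^2}{12}\Big)=uP(u),$$
where
$$P(u)=\frac14-\frac{5u}{24}+\frac{103u^2}{1200}-\frac{3u^3}{125}+\frac{u^4}{750}+\frac{u^5}{4500}.$$
On $[0,u_0]$ we have $P'(u)\le-0.2+0.18u-0.05u^2<0$. Also $P(u_0)>0.003$. So $P>0$ on $[0,u_0]$, which proves (ii).

**(iii) $\nu\le\Lambda\chi_1$ on $(u_0,\infty)$.** On this interval put $\Gamma=\nu/\chi_1=8\nu/(7\nu')$. Since $\nu(u_0)<3.1$ and $\nu'(u_0)>1.79$, we have $\Gamma(u_0+)<2<\Lambda(u_0)$. Moreover $\Gamma'=\frac87-\frac\Gamma8$ and $\Lambda'=1-\frac\Lambda{23}$. Since $\Lambda>2$,
$$(\Lambda-\Gamma)'+\frac{\Lambda-\Gamma}8=\frac{15}{184}\Lambda-\frac17>0 .$$
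Hence $e^{u/8}(\Lambda-\Gamma)$ is increasing and stays positive.

We now verify (5) with $\eta=0$.

If $V(t)\le u_0$, then (i) and Chebyshev's association inequality give $\langle\chi_1\rangle\le\langle e^u\rangle\langle e^{-u}\chi_1\rangle$. By (ii),
$$\gamma\le2\Big(1-\frac{\langle e^{-u}\chi_1\rangle}{\langle\chi_1\rangle}\Big)\le2\Big(1-\frac1{\langle e^u\rangle}\Big),$$
and Lemma 5 gives (5).

If $V(t)>u_0$, then $\Lambda(V(t))>2$. By (ii) and (iii), $\nu\le\Lambda(V(t))\chi_1$ on $[0,V(t)]$. Thus $\gamma\le\Lambda(V(t))$. Lemma 6 gives (5), because the last two terms of (11) are nonnegative.

Proposition 4 completes the proof. ∎

## 7. Proof of Theorem 2(c)

Let $2<\beta<3$. Let $U$ be uniform on $[-\frac12,\frac12]$, and let $Y$ be independent of $U$ with density $\frac{\beta-1}2(1+|y|)^{-\beta}$. The pair $(U,Y)$ is symmetric and $\kappa$-concave with $\kappa=1/(2-\beta)$. These values of $\kappa$ cover $(-\infty,-1)$.

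Let $(U',Y')$ be an independent copy of $(U,Y)$, and put $\Delta=|Y-Y'|$. Then $\mathbb E\Delta<\infty$. The density $k$ of $\Delta$ is continuous and satisfies $k(y)\ge cy^{-\beta}$ for $y\ge1$, with some $c>0$.

The integral of a squared density equals the density at $0$ of the difference of two independent copies. Since $U-U'$ has density $(1-|x|)_+$, for $\theta>0$ we get
$$\phi(\theta):=e^{-h_2(U+\theta Y)}=\mathbb E(1-\theta\Delta)_+ .$$
As $\theta\downarrow0$, we have $\phi\to1$ and $|\phi'|\le\mathbb E\Delta$, while
$$\phi''(\theta)=\theta^{-3}k(1/\theta)\ge c\,\theta^{\beta-3}\to\infty .$$
Therefore $(1/\phi)''=(2\phi'^2-\phi\phi'')/\phi^3<0$ for small $\theta>0$. So $N_2$ is not a norm.

For Shannon entropy, $h\ge h_2$ gives
$$e^{h(U+\theta Y)}\ge1/\phi(\theta)=1+\theta\,\mathbb E\Delta+o(\theta).$$
The triangle inequality would bound the left side by $1+\theta e^{h(Y)}$, and so would force $\mathbb E\Delta\le e^{h(Y)}$. However,
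$$\mathbb E\Delta\ge\mathbb E|Y|=\frac1{\beta-2},\qquad h(Y)=\log\frac2{\beta-1}+\frac\beta{\beta-1}\le2+\log2 .$$
Hence $N_1$ is not a norm when $\kappa=1/(2-\beta)<-2e^2$. ∎

Two questions are not settled here: whether (1) holds for log-concave pairs without symmetry, and what the exact range of $\kappa$ is for Shannon entropy.
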